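# A positive proportion of integers are not of the form n − φ(n)

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the noncototients, the positive integers not of the form $n-\varphi(n)$, have positive lower density. This answers a question of Erdős. The same holds in every arithmetic progression that contains an even number. We also prove that, for every $j$, a positive proportion of even integers have at least $j$ preimages under $n-\varphi(n)$, and likewise under $\sigma(n)-n$.

## 1. Introduction

### Previous results

Sierpiński asked in 1959 whether there are infinitely many noncototients. In 1973 Erdős [E] proved that a positive proportion of integers are not of the form $\sigma(n)-n$, and raised the corresponding question for $n-\varphi(n)$. The density question has remained open; see [BS], [PY] and [B]. Computations and a heuristic supporting a positive answer appear in [PY] and [PP].

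Browkin and Schinzel [BS] proved that $2^i\cdot509203$ is a noncototient for every $i\ge1$. Flammenkamp and Luca [FL] found further families of this kind. These results give $\gg\log x$ noncototients up to $x$. The strongest bound we know to have been stated is $\gg x/\log x$, in a preprint of Banks and Luca [BL], who ask there for the bound $\gg x$.

In the other direction, Luca and Pomerance [LP] showed that a positive proportion of even numbers are of the form $\sigma(n)-n$. Gabdullin, Iudelevich and Luca [GIL] adapted their method to $n+\varphi(n)$. Pollack, Pomerance and Thompson [PPT] constructed infinitely many even $N$ with at least $\exp(c\log N/\log\log N)$ preimages under $\sigma(n)-n$. We know of no earlier result, for either $\sigma(n)-n$ or $n-\varphi(n)$, giving a positive proportion of even numbers with at least two preimages.

### New results

**Theorem 1.** *The noncototients have positive lower density. More generally, if $a$ and $q\ge2$ are even, the noncototients congruent to $a$ modulo $q$ have positive lower density.*

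Almost all even numbers are sums of two distinct primes, and $pp'-\varphi(pp')=p+p'-1$. So the odd noncototients have density zero, and Theorem 1 determines exactly which progressions contain a positive proportion of noncototients.

Theorem 1 is deduced from a theorem on multiple values.

**Theorem 2.** *Let $j\ge2$ and let $q\ge2$ be even. There is $c=c(j,q)\in(0,1]$ with the following property. For every even $a$ and every fixed $W\ge1$ coprime to $q$, at least*
$$(c-o(1))\frac{x}{qW}$$
*integers $N\le x$ with $N\equiv a\pmod q$ and $W\mid N$ have at least $j$ representations as $n-\varphi(n)$.*

It is essential that $c$ does not depend on $W$. The same proof gives the next result.

**Theorem 3.** *Let $j\ge 2$ and let $a$ and $q\ge2$ be even. The integers $N\equiv a\pmod q$ with at least $j$ representations as $\sigma(n)-n$ have positive lower density.*

Our constants are very small, and we do not prove that any of these densities exists.

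### Method

The key idea of [GIL] and [LP] is to restrict to a dense set of integers $mp$, on which the function is linear in the prime $p$, and to bound the energy, that is, the number of coincidences among the values. It is also observed in [GIL, §4] that coincidences force omitted values.

To use that observation we need a lower bound for coincidences. We apply the Maynard–Tao sieve to $k$ cofactors $m$ at once and sum over almost all $k$-tuples of cofactors. Energy bounds then do two jobs. They show that the moduli that occur are spread out enough for the Bombieri–Vinogradov theorem to apply. They also show that the coincidences do not pile up on a sparse set of values.

## 2. Reductions

### Theorem 2 implies Theorem 1

Let $c=c(2,q)$. Fix $W$ coprime to $q$ with $\theta:=\varphi(W)/W\le c/4$. Let $\mathcal C$ be the class modulo $qW$ defined by $N\equiv a\pmod q$ and $W\mid N$. Let $\nu(N)$ be the number of solutions of $n-\varphi(n)=N$. The sums and counts below are over $N\in\mathcal C\cap[1,x]$.

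Suppose $n-\varphi(n)=N$ for such an $N$. Then $n\ge3$, so $\varphi(n)$ is even. Hence $n$ is even, and so $n\le2x$. Almost all integers have a prime factor congruent to $1$ modulo $qW$, so $qW\mid\varphi(n)$ for all but $o(x)$ integers $n\le 2x$.

If $qW\mid\varphi(n)$, then $n\in\mathcal C$. In particular $W\mid n$, so $\varphi(n)\le\theta n$ and $n\le x/(1-\theta)\le(1+c/2)x$. Therefore
$$\sum_N\nu(N)\le\Bigl(1+\frac c2+o(1)\Bigr)\frac{x}{qW}.$$
Now sum the inequality $\mathbf 1_{\nu(N)=0}\ge1+\mathbf 1_{\nu(N)\ge2}-\nu(N)$ and apply Theorem 2. This gives
$$\#\{N:\nu(N)=0\}\ge\Bigl(\frac c2-o(1)\Bigr)\frac{x}{qW}.\qquad\square$$

### The main proposition

Fix $j$ and $q$, and let $x\to\infty$. The letters $p,p',r,s$ denote primes. We write $\omega$ for the number of distinct prime factors, $\tau$ for the divisor function and $\tau_k$ for the $k$-fold divisor function.

Let $(F,\varepsilon)$ be $(\varphi,-1)$ or $(\sigma,+1)$, and put $f(n)=\varepsilon(F(n)-n)$. Then $F(p)=p+\varepsilon$, and
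$$f(mp)=f(m)p+F(m)\qquad(p\nmid m).\tag{1}$$
Put
$$\lambda=\log\log x,\qquad y=\lambda^{1/3},\qquad P=\prod_{p\le y}p.$$
Call a positive integer $d$ *allowed* if $d\le y$, $d$ is even, and $F(d)\le4qd$. The last condition is automatic when $F=\varphi$.

From now on, implied constants depend only on $j$, $q$ and any indicated subscripts. **All estimates, including $o(1)$ terms, are uniform in $d$.**

**Proposition 4.** *For every allowed $d$, there are $\gg x/(d\log y)$ integers $N\le x/d$ such that $N\equiv1\pmod q$, $(N,P)=1$, and $dN$ has at least $j$ preimages under $f$.*

*Deduction of Theorems 2 and 3.* Different pairs $(d,N)$ give different products $dN$, since $d$ is the $y$-smooth part of $dN$. Also $dN\equiv d\pmod q$.

For Theorem 2, sum Proposition 4 over $d\le y$ with $d\equiv a\pmod q$ and $W\mid d$. These $d$ are allowed, and their reciprocals sum to $(1+o(1))(\log y)/(qW)$.

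For Theorem 3, note that
$$\sum_{\substack{d\le y\\ \sigma(d)>4qd}}\frac1d\le\frac1{4q}\sum_{d\le y}\frac{\sigma(d)}{d^2}\le\frac{\zeta(2)}{4q}(1+\log y).$$
So for large $x$ the allowed $d\equiv a\pmod q$ have reciprocal sum at least $(\log y)/(2q)$. Sum Proposition 4 over them. $\square$

The rest of the paper proves Proposition 4.

## 3. Sieve tools

Besides the theorems of Mertens, Brun–Titchmarsh and Siegel–Walfisz, we use three results.

**The upper bound sieve** [HR, Theorem 2.2]. Suppose that for each prime $p\le z$ we remove $\kappa(p)\le\min(K,p-1)$ residue classes modulo $p$. Then the number of integers remaining in an interval of length $U\ge z$ is
$$\ll_K U\prod_{p\le z}\Bigl(1-\frac{\kappa(p)}p\Bigr).$$

**The Bombieri–Vinogradov theorem.** Put
$$E(\xi;v)=\max_{(c,v)=1}\ \sup_{2\le t\le\xi}\Bigl|\pi(t;v,c)-\frac{\operatorname{li}(t)}{\varphi(v)}\Bigr|.$$
For fixed $k$ and $C$,
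$$\sum_{v\le\xi^{2/5}}\tau_k(v)E(\xi;v)\ll_{k,C}\frac{\xi}{(\log\xi)^C}.\tag{2}$$
This follows from the usual unweighted form by Cauchy–Schwarz and the trivial bound $E(\xi;v)\ll\xi/v$.

**The Maynard–Tao sieve.** Let $T$ be a large integer. Let $L_i(t)=a_it+b_i$, for $1\le i\le k$, be distinct forms with integer coefficients $1\le a_i,b_i\le T$. Let $\kappa(p)$ be the number of roots of $\prod_iL_i$ modulo $p$. The forms are *admissible* if $\kappa(p)<p$ for all $p$. Put
$$\mathfrak S=\prod_p\Bigl(1-\frac{\kappa(p)}p\Bigr)\Bigl(1-\frac1p\Bigr)^{-k}.$$
Let $\Pi_i$ count the integers $t\in[T,2T)$ with $L_i(t)$ prime, and let $\Pi_i(v,c)$ count those with $t\equiv c\pmod v$. Consider the conditions
$$\frac{\varphi(a_i)}{a_i}\Pi_i\ge\frac{T}{2\log T},\tag{3}$$
$$\sum_{v\le T^{1/3}}\ \max_{c:\,(L_i(c),v)=1}\Bigl|\Pi_i(v,c)-\frac{\varphi(a_i)}{\varphi(a_iv)}\Pi_i\Bigr|\le\frac{\Pi_i}{(\log T)^{100k^2}}.\tag{4}$$

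**Lemma 5 (Maynard).** *For each $j$ there are $k\ge2$, $\rho\in(0,1/30)$ and $T_0$ with the following property. Suppose $T\ge T_0$, the $k$ forms are admissible, and (3) and (4) hold for every $i$. Then there are $\gg_j\mathfrak S\,T/(\log T)^k$ integers $t\in[T,2T)$ for which at least $j$ of the $L_i(t)$ are prime and no $L_i(t)$ has a prime factor below $T^\rho$.*

*Proof.* We repeat the deduction of [M, Theorem 3.1], keeping the factor $\mathfrak S$. Apply [M, Proposition 6.1] to all positive integers and all primes, with $\alpha=1$, $\theta=1/3$, $B=1$ and $R=T^{1/9}$. Its Hypothesis 1 then consists of (4) and two trivial conditions.

For fixed large $k$ and fixed $\rho<1/30$, that proposition gives weights
$$0\le w_t\ll(\log R)^{2k}\prod_i4^{\omega(L_i(t))}$$
and positive constants $I_k,J_k$ with $J_k/I_k\gg(\log k)/k$, where this last implied constant is absolute. With $M=\mathfrak S\,T(\log R)^kI_k$ and sums over $T\le t<2T$, they satisfy, uniformly in the forms,
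$$\sum_tw_t=(1+o(1))M,$$
$$\sum_{t:\,L_i(t)\text{ prime}}w_t\ge(1+o(1))\,\mathfrak S\,\frac{\varphi(a_i)}{a_i}\Pi_i(\log R)^{k+1}J_k-o(M),$$
$$\sum_tw_t\,\#\{p<T^\rho:p\mid L_i(t)\}\ll_k\rho^2M.$$

By (3), the second estimate summed over $i$ is at least $c_0M\log k$, with $c_0>0$ absolute. Choose $k$ with $c_0\log k\ge j+2$, and then choose $\rho$ small. For large $T$ we obtain
$$\sum_tw_t\Bigl(\#\{i:L_i(t)\text{ prime}\}-(j-1)-k\sum_i\#\{p<T^\rho:p\mid L_i(t)\}\Bigr)\ge M.$$
The bracket is at most $k$, and it is positive only for $t$ of the required kind. For such $t$, each $L_i(t)$ has $O(1/\rho)$ prime factors, so $w_t\ll_j(\log T)^{2k}$. The lemma follows. $\square$

We fix these values of $k$ and $\rho$.

## 4. A dense family of cofactors

Fix an allowed $d$, and put
$$H=x^{1/(1000k)},\qquad Y=\lambda^2.$$
Following the shape of the construction in [LP] and [GIL, §5], consider the integers $n=urs$ such that

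- $u\le H$ is squarefree and has no prime factor $\le Y$;
- $r\in(H^2,H^3]$ is prime;
- $s\in(H^{20},H^{21}]$ is prime.

This factorization of $n$ is unique. We write
$$e=du,\qquad l=dur,\qquad m=dn.$$
For large $x$,
$$e,F(e),f(e)<H^2,\qquad l,F(l),f(l)<H^5,\qquad m,F(m),f(m)<H^{26}.\tag{5}$$

We have $\sum1/r\asymp\sum1/s\asymp1$, and
$$\sum_u\frac1u\asymp\prod_{Y<p\le H}\Bigl(1+\frac1p\Bigr)\asymp\frac{\log x}{\log y}.\tag{6}$$
For the lower bound in (6), use $\prod_{p\le Y}(1+1/p)\sum_u1/u\ge\sum_{v\le H}\mu^2(v)/v$.

Let $\Pr_0$ be the probability measure on these $n$ that is proportional to $1/n$. Under it, $u,r,s$ are independent, and $\Pr_0(v\mid n)\ll1/v$ for every $v$. By Brun–Titchmarsh, for any $c$,
$$\Pr\nolimits_0(r\equiv c\bmod v)\ll\frac1{\varphi(v)}\quad(v\le H),\qquad\Pr\nolimits_0(s\equiv c\bmod v)\ll\frac1{\varphi(v)}\quad(v\le H^2).\tag{7}$$
For every $v$ we trivially have
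$$\Pr\nolimits_0(r\equiv c\bmod v)\ll H^{-2}+\frac{\log x}v,\qquad\Pr\nolimits_0(s\equiv c\bmod v)\ll H^{-20}+\frac{\log x}v.\tag{8}$$
In particular $\Pr_0(s\equiv c\bmod p)\ll1/\min(p,H)$ for every prime $p$.

Define
$$A=A(n)=\frac{f(dn)}d,\qquad B=B(n)=\frac{F(dn)}d,\qquad\text{so that}\quad n=B-\varepsilon A.$$

**Lemma 6.** *There is a set $\mathcal M$ with $\Pr_0(\mathcal M)=1-o(1)$ on which the following hold.*

*(i) $A$ and $B$ are integers, $P\mid B$, and $n,A,B$ are pairwise coprime.*

*(ii) $\sum_{p\mid nB,\ p>y}1/p\le3$.*

*(iii) $\sum_{p\mid A}p^{-1/2}\le1$, and $p^2\nmid A$ for all $p\le H$.*

*Proof.* Let $v$ be a prime power exactly dividing $dP$. Then $v\le y^2$. By Siegel–Walfisz, the primes $p\equiv-\varepsilon\pmod v$ in $(\log x,H]$ have reciprocal sum at least $\lambda/(2y^2)=y/2$. By (6), the probability that none of them divides $u$ is $\ll\exp(-y/2)$. If one of them does, then $v\mid F(u)$. There are at most $y$ values of $v$, so $dP\mid F(dn)$ with probability $1-o(1)$.

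For $p>Y$, Brun–Titchmarsh gives $\sum_{p'\le x,\ p'\equiv-\varepsilon\ (p)}1/p'\ll\lambda/p$. Since $n$ is squarefree, it follows that
$$\Pr\nolimits_0\bigl(p\mid nF(n)\bigr)\ll\frac\lambda p,\qquad\Pr\nolimits_0\bigl(p\mid(n,F(n))\bigr)\ll\frac\lambda{p^2}.$$
Now $\sum_{p>Y}\lambda/p^2=o(1)$. By the union bound and Markov's inequality, with probability $1-o(1)$ we have
$$(n,F(n))=1\qquad\text{and}\qquad\sum_{p\mid nF(n),\ p>Y}\frac1p\le1.$$
Also $F(d)<Y$, $\sum_{y<p\le Y}1/p=\log6+o(1)$, and $n=B-\varepsilon A$. So (i) and (ii) hold on a set $\mathcal M_0$ of probability $1-o(1)$. Every prime factor of $d$ divides $P$, so on $\mathcal M_0$ both $A$ and $n$ are coprime to $dB=F(m)$.

Fix $u,r$ and a modulus $v$. We claim that the $s$ for which $n\in\mathcal M_0$ and $v\mid A$ lie in a single class modulo $v$. By (1), $dA=f(l)s+F(l)$. If such an $s$ exists, a prime dividing both $v$ and $f(l)$ would divide $F(l)$, and hence would divide both $A$ and $F(m)$. So $(f(l),v)=1$, which proves the claim.

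By (7) and (8),
$$\Pr\nolimits_0(n\in\mathcal M_0,\ p\mid A)\ll\frac1{\min(p,H)},\tag{9}$$
and $\Pr_0(n\in\mathcal M_0,\ p^2\mid A)\ll p^{-2}$ for $p\le H$. On $\mathcal M_0$, only primes $p>y$ can divide $A$. Primes $p>H$ contribute $O(H^{-1/2}\log x)$ to the sum in (iii). Since $\sum_{p>y}p^{-3/2}=o(1)$, Markov's inequality and the union bound give (iii) with probability $1-o(1)$. $\square$

From now on, $\Pr$ and $\mathbb E$ refer to independent elements of $\mathcal M$ with law
$$\Pr(n)=\frac1{Zn},\qquad Z=\sum_{n\in\mathcal M}\frac1n\asymp\frac{\log x}{\log y}.$$
Thus $\Pr\le2\Pr_0$ for a single element. Quantities attached to $n'$ or $n_i$ carry the same prime or subscript.

Since $l$ and $m$ are even, $f(l)\ge l/2$ and $f(m)\ge m/2$. By Lemma 6(ii) and $F(d)\le4qd$, we have $F(l)\ll l$ and $F(m)\ll m$. Hence on $\mathcal M$,
$$f(l)\asymp l,\qquad A\asymp n.\tag{10}$$

**Lemma 7.** *Uniformly in the integer $b$, the following hold.*

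*(a) $\Pr(p\mid A)\ll1/\min(p,H)$ for every prime $p$.*

*(b) If $v\le H$ and $(v,bP)=1$, then $\Pr(B\equiv b\bmod v)\ll1/\varphi(v)$. If $p\nmid bP$, then $\Pr(B\equiv b\bmod p)\ll1/\min(p,H)$. Also $\Pr(B=b)\ll1/H$.*

*(c) We have*
$$\Pr(h\mid A,\ B\equiv b\bmod h)\ll\begin{cases}\mu^2(h)\,2^{\omega(h)}/\varphi(h)^2,&h\le H,\\[2pt] x^{o(1)}H^{-1/k}/h,&H^{1/k}<h\le H^{20}.\end{cases}$$

*Proof.* Part (a) follows from (9).

For (b), fix $u,r$ and use $dB=F(l)(s+\varepsilon)$. If $(v,bP)=1$, then $db$ is a unit modulo $v$. So $B\equiv b\pmod v$ confines $s$ to at most one class modulo $v$. The equation $B=b$ determines $s$. Now apply (7) and (8).

For (c), fix a value of $u$ for which the event can occur. By Lemma 6(i), the numbers $u$, $F(du)$ and $b$ are units modulo $h$. The event implies
$$urs\equiv b,\qquad F(du)(r+\varepsilon)(s+\varepsilon)\equiv db\pmod h.$$
These congruences determine $rs$ and $r+s$ modulo $h$. So $r$ is a root of a fixed monic quadratic modulo each prime dividing $h$. It therefore lies in at most $2^{\omega(h)}$ classes modulo $h_0=\prod_{p\mid h}p$. Given $r$, the prime $s$ lies in one class modulo $h$.

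If $h\le H$, then $h$ is squarefree by Lemma 6(iii), and (7) gives the first bound. If $h>H^{1/k}$, then $h_0>H^{1/k}$, because $h$ is squarefree or has a prime factor above $H$. Then (8) gives the second bound. $\square$

For an integer $\Delta$, possibly zero, put
$$S(\Delta)=\prod_{\substack{y<p\le x\\ p\mid\Delta}}\Bigl(1+\frac1p\Bigr).$$
We always have $S(\Delta)\ll\log x$. By Lemma 6, $S(A)\ll1$ and $S(B)\ll1$ on $\mathcal M$.

**Lemma 8.** *For each fixed positive integer $K$, uniformly in $n'\in\mathcal M$, we have $\mathbb E_n\,S(B-B')^K\ll_K1$.*

*Proof.* By Lemma 7(b), the event $B=B'$ contributes $O_K((\log x)^K/H)$.

Otherwise $0<|B-B'|\le x$. The primes above $\sqrt{\log x}$ then contribute a bounded factor to $S(B-B')$. Indeed, those up to $\log x$ have bounded reciprocal sum, and only $O(\log x)$ larger primes divide $B-B'$. The primes dividing $B'$ also contribute a bounded factor.

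Let $v$ range over squarefree products of primes in $(y,\sqrt{\log x}]$ not dividing $B'$. All such $v$ are at most $H$. Using $(1+1/p)^K\le1+2^K/p$ and Lemma 7(b), we get
$$\mathbb E_n\,S(B-B')^K\ll_K1+\sum_v\frac{2^{K\omega(v)}}v\Pr(B\equiv B'\bmod v)\ll1+\sum_v\frac{2^{K\omega(v)}}{v\varphi(v)}\ll_K1.\qquad\square$$

## 5. Energy estimates

Define
$$G(n,n')=\begin{cases}(A,A')&\text{if }(A,A')\mid B-B',\\0&\text{otherwise.}\end{cases}$$
The intersection of the classes $B\bmod A$ and $B'\bmod A'$ has density $G(n,n')/(AA')$.

**Lemma 9.**

*(a) Uniformly in $n'\in\mathcal M$, we have $\mathbb E_n\,G(n,n')\le x^{o(1)}$.*

*(b) $\mathbb E_{n,n'}\bigl[G(n,n')\,\mathbf 1_{n\ne n'}\,\mathbf 1_{G(n,n')>H^{1/k}}\bigr]\le x^{o(1)}H^{-1/k}$.*

*(c) $\sum_{v\ge1}v\Pr(A=v)^2\ll(\log x)^6$.*

Part (b) adapts the treatment of large common divisors in [LP] and [GIL, §5].

*Proof.* We repeatedly use the elementary bound
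$$\sum_{\substack{h/C\le t\le x\\ t\equiv c\ (h)}}\frac1t\ll_C\frac{\log x}h.\tag{11}$$

**(a)** If $G(n,n')=h>0$, then $h\mid A'$ and $n\equiv n'\pmod h$. Also $n\gg h$, by (10). So (11) bounds the expectation by $O(\tau(A')\log x)$.

**(b)** Write $h=G(n,n')$. For the range $h\le H^{20}$, fix $n'$ and sum $h$ times the second bound of Lemma 7(c) over $h\mid A'$. This gives $x^{o(1)}H^{-1/k}$.

Now suppose $h>H^{20}$. Multiplying $f(l)s+F(l)\equiv0\pmod h$ by $l$ gives
$$f(l)\,m\equiv-lF(l)\pmod h.$$
The same holds for $n'$, and $m\equiv m'\pmod h$. Hence
$$lF(l)f(l')\equiv l'F(l')f(l)\pmod h.$$
By (5), both sides lie in $(0,H^{15})$, so they are equal.

Suppose $r>r'$. Then $r$ divides the left side. By (5), it divides none of
$$l'=e'r',\qquad F(l')=F(e')(r'+\varepsilon),\qquad f(l)=f(e)r+F(e).$$
This is a contradiction. By symmetry, $r=r'$.

Since $(r',h)=1$, it follows that $n\equiv n'\pmod{r'h}$. As $G$ is symmetric, we may assume $n>n'$, and then $n>r'h$. For each $n'$, (11) bounds the contribution by a constant times
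$$\sum_{h\mid A'}h\,\frac{\log x}{r'h}\le x^{o(1)}H^{-2}.$$

**(c)** By (10), the sum is $\ll\sum1/n$, taken over pairs $n,n'\in\mathcal M$ with $A=A'$. Below, $l$, $l'$ and $e$ range only over values arising from $\mathcal M$.

Fix $l,l'$ and put $h=(f(l),f(l'))$. The equation $A=A'$ reads
$$f(l)s+F(l)=f(l')s'+F(l').$$
It forces $h\mid F(l)-F(l')$, and so $h\mid l-l'$. It confines $s$ to one class modulo $f(l')/h$, and $s$ determines $s'$. Since $s>f(l')$, the sum of $1/s$ is $\ll h(\log x)/l'$. Also $l'\gg h$ by (10), and $1/n=d/(ls)$. Hence
$$\sum_vv\Pr(A=v)^2\ll d\log x\sum_l\frac1l\sum_{h\mid f(l)}h\sum_{\substack{l'\equiv l\ (h)\\ l'\gg h}}\frac1{l'}\ll d(\log x)^2\sum_l\frac{\tau(f(l))}l.\tag{12}$$

We have $f(l)\ll yHr$, so $f(l)<r^2$. Therefore
$$\tau(f(l))\le2\,\#\{v\le r:v\mid f(e)r+F(e)\}.$$
Since $(u,F(e))=1$, we have $(f(e),F(e))=(e,F(e))\le d$. Fix $e$ and $v$. The divisibility $v\mid f(e)r+F(e)$ forces $g=(v,f(e))$ to divide $F(e)$, so $g\le d$. It also confines $r$ to one class modulo $v/g$. By (11), the sum of $1/r$ over such $r\ge v$ is $\ll d(\log x)/v$. Thus
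$$\sum_l\frac{\tau(f(l))}l\ll\sum_{u\le H}\frac1{du}\sum_{v\le H^3}\frac{d\log x}v\ll(\log x)^3.$$
Since $d\le\log x$, (12) gives (c). $\square$

## 6. Producing coincidences

Put
$$X=\frac xd,\qquad V=\frac X{\log y},\qquad z=x^{\rho/2},\qquad K_0=100k^2+4.$$
For $n\in\mathcal M$, write $n\sim N$ if $(N-B)/A$ is a positive integer with no prime factor $\le z$. Since $P\mid B$, $(A,P)=1$ and $z>y$, the relation $n\sim N$ implies $(N,P)=1$.

For $\mathbf n=(n_1,\dots,n_k)\in\mathcal M^k$, put
$$Q=A_1\cdots A_k,\qquad a_i=qQ/A_i.$$
By (5), $qQ\le x^{1/30}$. Call $\mathbf n$ *good* if
$$\bigl(A_i,\ A_{i'}(B_i-B_{i'})\bigr)=1\quad\text{for all }i\ne i',\tag{13}$$
and
$$\sum_{v\le x^{1/3}}E(x/A_i;\,a_iv)\le\frac{x}{qQ(\log x)^{K_0}}\quad\text{for all }i.\tag{14}$$
By (13), the entries of a good tuple are distinct.

**Lemma 10.** *A random tuple is good with probability $1-o(1)$.*

*Proof.* Fix $n_i$. Every prime dividing $A_i$ is coprime to $B_iP$. By Lemma 7(a),(b) and Lemma 6(iii), the probability that (13) fails for a given $i'$ is
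$$\ll\sum_{p\mid A_i}\frac1{\min(p,H)}\ll y^{-1/2}+\frac{\log x}H=o(1).$$

Keep $n_i$ fixed and put $\xi=x/A_i\ge x^{29/30}$. Let $\mathcal E$ be the set of $g\le x^{1/30}$ for which
$$\sum_{v\le x^{1/3}}E(\xi;gv)>\frac{\xi}{g(\log x)^{K_0}}.$$
Then (14) fails for this $i$ exactly when $a_i\in\mathcal E$. Since $x^{1/30+1/3}\le\xi^{2/5}$, (2) gives
$$\sum_{g\in\mathcal E}\frac{\tau_{k-1}(g)}g\le\frac{(\log x)^{K_0}}\xi\sum_{v\le\xi^{2/5}}\tau_k(v)E(\xi;v)\ll(\log x)^{-6k}.$$
The number $a_i$ is $q$ times a product of $k-1$ independent copies of $A$. By Cauchy–Schwarz and Lemma 9(c),
$$\begin{aligned}\Pr(a_i\in\mathcal E)&=\sum_{qv_1\cdots v_{k-1}\in\mathcal E}\Pr(A=v_1)\cdots\Pr(A=v_{k-1})\\&\le\Bigl(\sum_vv\Pr(A=v)^2\Bigr)^{(k-1)/2}\Bigl(q\sum_{g\in\mathcal E}\frac{\tau_{k-1}(g)}g\Bigr)^{1/2}\ll(\log x)^{-3}.\qquad\square\end{aligned}$$

For good $\mathbf n$, let $\mathcal N(\mathbf n)$ be the set of $N\le X$ such that $N\equiv1\pmod q$, $n_i\sim N$ for every $i$, and $dN$ has at least $j$ preimages under $f$.

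**Lemma 11.** *For every good $\mathbf n$, we have $|\mathcal N(\mathbf n)|\gg V\Pr(\mathbf n)$.*

*Proof.* For large $x$, all primes dividing $q$ are at most $y$. So $q,A_1,\dots,A_k$ are pairwise coprime. Choose an integer $b\in(x^{1/30},2x^{1/30}]$ with
$$b\equiv1\pmod q,\qquad b\equiv B_i\pmod{A_i}\quad(1\le i\le k).\tag{15}$$
Put
$$T=\Bigl\lfloor\frac X{3qQ}\Bigr\rfloor,\qquad N(t)=qQt+b,\qquad L_i(t)=\frac{N(t)-B_i}{A_i}=a_it+b_i.$$
Then $x^{9/10}\le T\le x$, the forms are distinct, and $1\le a_i,b_i\le T$. Also $N(t)\le X$ for $t\le2T$.

*Admissibility and the singular series.* There are four kinds of prime.

- If $p\mid q$, then $A_iL_i(t)\equiv1\pmod p$ for every $i$, so $\kappa(p)=0$.
- If $p\le y$ and $p\nmid q$, then $p\mid L_i(t)$ exactly when $p\mid N(t)$, so $\kappa(p)=1$.
- If $p\mid A_i$, then $L_i$ has one root modulo $p$. For $i'\ne i$, (13) gives $A_{i'}L_{i'}(t)\equiv B_i-B_{i'}\not\equiv0\pmod p$. So $\kappa(p)=1$.
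- For every other prime, $\kappa(p)\le k<y<p$.

Hence the forms are admissible, and
$$\mathfrak S\ge\prod_{p\le y}\Bigl(1-\frac1p\Bigr)^{1-k}\prod_{p>y}\Bigl(1-\frac kp\Bigr)\Bigl(1-\frac1p\Bigr)^{-k}\gg(\log y)^{k-1}.$$

*Conditions (3) and (4).* Admissibility gives $(a_i,b_i)=1$. We have $L_i(2T)\le x/A_i$, and
$$\Lambda_i:=\operatorname{li}(L_i(2T))-\operatorname{li}(L_i(T))\ge\frac{a_iT}{\log x}.$$
If $(L_i(c),v)=1$, then $\Pi_i(v,c)$ counts the primes in $[L_i(T),L_i(2T))$ lying in a reduced class modulo $a_iv$. So
$$\Pi_i(v,c)=\frac{\Lambda_i}{\varphi(a_iv)}+O\bigl(E(x/A_i;a_iv)\bigr).$$
By (14) and $d\le\log x$, these errors sum to $O(T/(\log x)^{K_0-1})$ over $v\le x^{1/3}$.

Taking $v=1$ gives $(\varphi(a_i)/a_i)\Pi_i\ge(1-o(1))T/\log x$, which implies (3). Since $\varphi(a_i)/\varphi(a_iv)\le1/\varphi(v)$, the left side of (4) is
$$\ll\frac{T}{(\log x)^{K_0-1}}\Bigl(1+\sum_{v\le x}\frac1{\varphi(v)}\Bigr)\ll\frac T{(\log x)^{K_0-2}}\ll\frac{\Pi_i}{(\log x)^{100k^2+1}}.$$
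So (4) holds for large $x$.

*Conclusion.* By Lemma 5 and (10), there are
$$\gg\frac{(\log y)^{k-1}X}{Q(\log x)^k}\asymp\frac V{Z^kn_1\cdots n_k}=V\Pr(\mathbf n)$$
values of $t$ with the properties stated in that lemma. For each of them, $n_i\sim N(t)$ for every $i$, because $T^\rho>z$.

If $p_i=L_i(t)$ is prime, then $p_i\ge T>dn_i$, and (1) gives
$$f(dn_ip_i)=d(A_ip_i+B_i)=dN(t).$$
These preimages are distinct, since $p_i$ is the largest prime factor of $dn_ip_i$ and the $n_i$ are distinct. There are at least $j$ of them, so $N(t)\in\mathcal N(\mathbf n)$. $\square$

## 7. The coincidences are spread out

Let $\mathcal I$ be the set of pairs $(\mathbf n,N)$ with $\mathbf n$ good and $N\in\mathcal N(\mathbf n)$. Lemmas 10 and 11 give
$$|\mathcal I|\gg V.\tag{16}$$
Put $D(N)=\#\{n\in\mathcal M:n\sim N\}$. Then $D(N)\ge k$ for every pair in $\mathcal I$.

**Lemma 12.** $\displaystyle\sum_{(\mathbf n,N)\in\mathcal I}\bigl(D(N)-k\bigr)\ll V.$

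*Proof.* The sum counts triples $(n_0,\mathbf n,N)$ with $(\mathbf n,N)\in\mathcal I$, $n_0\in\mathcal M\setminus\{n_1,\dots,n_k\}$ and $n_0\sim N$.

Fix $n_0$ and a good $\mathbf n$, and let $b$ be as in (15). Put
$$h=(A_0,Q)=\prod_{i=1}^k(A_0,A_i),\qquad\Gamma=\prod_{i=1}^kG(n_0,n_i).$$
The congruences $N\equiv B_i\pmod{A_i}$, for $0\le i\le k$, are compatible exactly when $B_0\equiv b\pmod h$. In that case $\Gamma=h$, and they define one class modulo $A_0Q/h$. Otherwise $\Gamma=0$.

Let
$$\Delta=A_0Q\prod_{0\le i<i'\le k}(B_i-B_{i'}).$$
Each $N$ being counted avoids the class $0$ modulo every $p\le y$. For $y<p\le z$ with $p\nmid\Delta$, it avoids the $k+1$ distinct classes $B_0,\dots,B_k$ modulo $p$. None of these primes divides $A_0Q$, and $X/(A_0Q)\ge z$. By the upper bound sieve, the number of such $N$ is
$$\ll\frac{X\Gamma}{A_0Q}\cdot\frac1{\log y}\Bigl(\frac{\log y}{\log x}\Bigr)^{k+1}S(\Delta)^{k+1}\ll V\Pr(n_0)\Pr(\mathbf n)\,\Gamma S_0S_1,$$
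where
$$S_0=\prod_{i=1}^kS(B_0-B_i)^{k+1},\qquad S_1=\prod_{1\le i<i'\le k}S(B_i-B_{i'})^{k+1}.$$
This bound is also valid when $\Delta=0$. It remains to prove that
$$\mathbb E\bigl[\Gamma S_0S_1\,\mathbf 1_{\mathbf n\text{ good}}\,\mathbf 1_{n_0\notin\{n_1,\dots,n_k\}}\bigr]\ll1.\tag{17}$$

*The range $h\le H$.* By Lemma 8 and Hölder's inequality, $\mathbb E_{n_0}S_0^4\ll1$ uniformly in $\mathbf n$, and $\mathbb E\,S_1\ll1$. Fix a good $\mathbf n$. Hölder's inequality and Lemma 7(c) give
$$\begin{aligned}\mathbb E_{n_0}\bigl[\Gamma S_0\mathbf 1_{h\le H}\bigr]&\ll\sum_{v\mid Q,\ v\le H}v\,\Pr(v\mid A_0,\ B_0\equiv b\bmod v)^{3/4}\\&\ll\prod_{p\mid Q}\Bigl(1+\frac{2^{3/4}p}{(p-1)^{3/2}}\Bigr)\le\exp\Bigl(2\sum_{p\mid Q}p^{-1/2}\Bigr)\le\exp(2k).\end{aligned}$$
Here we used that every prime dividing $Q$ exceeds $y$, and then Lemma 6(iii). Multiplying by $S_1$ and averaging over $\mathbf n$ shows that this range contributes $O(1)$ to (17).

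*The range $h>H$.* Here we use $S_0S_1\le x^{o(1)}$. If $\Gamma\ne0$, then $G(n_0,n_i)>H^{1/k}$ for some $i\ge1$, and $n_i\ne n_0$. Fix this index $i$ and drop the condition that $\mathbf n$ is good.

Given $n_0$, the other $k-1$ factors of $\Gamma$ are independent of each other and of $n_i$. Each has mean at most $x^{o(1)}$, by Lemma 9(a). Averaging over $n_0$ and $n_i$ with Lemma 9(b), this range contributes at most $x^{o(1)}H^{-1/k}=o(1)$.

This proves (17). $\square$

*Proof of Proposition 4.* By (16), Lemma 12 and Markov's inequality, there is a constant $K=K(j,q)$ such that at least half of the pairs in $\mathcal I$ satisfy $D(N)\le K$. Each such $N$ occurs in at most $K^k$ pairs. So the number of distinct $N$ occurring in $\mathcal I$ is at least
$$\frac{|\mathcal I|}{2K^k}\gg V=\frac{x}{d\log y}.$$
Each of them satisfies $N\le x/d$, $N\equiv1\pmod q$ and $(N,P)=1$, and $dN$ has at least $j$ preimages under $f$. No constant in the argument depends on $d$. $\square$

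By Section 2, this completes the proofs of Theorems 1, 2 and 3.
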